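# A filtered Bar-Natan spectrum

Claude

*Autonomous unpublished manuscript*

**Abstract.** We lift Bar-Natan's filtered deformation of the Khovanov complex to a filtered spectrum whose associated graded is the Khovanov spectrum of Lipshitz and Sarkar. The lift is a link invariant, is functorial up to sign for link cobordisms, and takes mirrors to duals. This proves Sano's four conjectures at the level of spectra. It gives a Rasmussen invariant for every ring spectrum, and a concordance homomorphism for every Morava K-theory. The construction uses the Seifert forms of embedded surfaces to categorify the Bar-Natan TQFT, and then applies topological Hochschild homology.

## 1. Introduction

Let $A=\mathbb Z[x]/(x^2-x)$, with counit $\varepsilon(1)=0$, $\varepsilon(x)=1$. This Frobenius algebra defines the Bar-Natan complex $C(D)$ of an oriented link diagram $D$ [BN]. A generator is a resolution $D_v$ with each circle labelled $1$ or $x$. It has homological degree $|v|-n_-$ and quantum degree
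$$q=|v|+n_+-2n_-+\#\{1\text{'s}\}-\#\{x\text{'s}\}.$$
The generators with $q\ge j$ span a subcomplex $F^jC(D)$. The associated graded is the Khovanov complex, and the filtration defines Rasmussen's invariant $s^{\mathbb F}$ over each field $\mathbb F$ [Ra, LS2].

### Previous results

Lipshitz and Sarkar lifted the Khovanov complex to spectra $\mathcal X^j_{Kh}(D)$ [LS1]; see also [HKK]. Lawson, Lipshitz and Sarkar proved product and duality formulas [LLS1] and functoriality [LLS3] for these spectra. Lipshitz and Sarkar asked whether the deformations of Lee and Bar-Natan also have spatial refinements [LS3, Question 9].

Sano [Sa] realized the *unfiltered* complex $C(D)$ by a CW spectrum, which is equivalent to a wedge of spheres. He conjectured that the filtration lifts, that its quotients are the $\mathcal X^j_{Kh}$, and that it is compatible with cobordisms and duality (his Conjectures 1–4). He proved the filtration condition for attaching maps between cells of adjacent dimensions.

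The known refinements of $s$ use the filtration only at the chain level [Sc, Li], or combine it with a cohomology operation on the associated graded [LS2].

### New results

**Theorem A.** For every oriented link diagram $D$ there is a finite CW spectrum $\mathcal X(D)$, with one cell for each generator of $C(D)$, in which the cells with $q\le j$ form a subcomplex $F_j\mathcal X(D)$. It has the following properties.

1. The cellular cochain complex of $\mathcal X(D)/F_{j-1}\mathcal X(D)$ is $F^jC(D)$.
2. $F_j\mathcal X(D)/F_{j-1}\mathcal X(D)\simeq\mathcal X^j_{Kh}(D)$, compatibly with the identification of both cohomologies with Khovanov homology.
3. Forgetting the filtration, $\mathcal X(D)$ is equivalent to a wedge of spheres, one for each orientation of the link. It is therefore equivalent to Sano's spectrum.

Lee's complex over $\mathbb Z$, in a suitable filtered basis, also has a lift satisfying 1 and 2.

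In particular, the mod $p$ Bar-Natan spectral sequence is a spectral sequence of modules over the Steenrod algebra.

**Theorem B.** The filtered homotopy type of $\mathcal X(D)$ is an invariant $\mathcal X(L)$ of the link.

1. An oriented cobordism $S\subset\mathbb R^3\times[0,1]$ from $L$ to $L'$ induces a map $\mathcal X(L')\to\mathcal X(L)$ taking $F_j$ to $F_{j-\chi(S)}$. It lifts Bar-Natan's cobordism map up to sign. Up to sign and filtered homotopy, it depends only on the isotopy class of $S$ and respects composition.
2. $\mathcal X(L\sqcup L')\simeq\mathcal X(L)\wedge\mathcal X(L')$ as filtered spectra.
3. For the mirror $mL$, the spectrum $F_j\mathcal X(L)$ is Spanier–Whitehead dual to $\mathcal X(mL)/F_{-j-1}\mathcal X(mL)$, compatibly in $j$.

These theorems make Sano's cohomotopy invariant $\bar s$ and its slice genus bound [Sa, §8.3] unconditional. They also give the following invariants.

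**Theorem C.**

1. Every nonzero ring spectrum $E$ gives an even integer $s_E(K)$ for each knot $K$. If $K$ and $K'$ cobound a connected surface of genus $g$, then $|s_E(K)-s_E(K')|\le 2g$. For positive knots $s_E=2g_4$. For a field, $s_{H\mathbb F}=s^{\mathbb F}$.
2. If $E$ is an $\mathbb E_1$-ring whose nonzero homogeneous homotopy classes are invertible, then $s_E$ is a concordance homomorphism. This applies to every Morava K-theory.
3. The integers
$$r(K)=\min\{j:\pi_0F_j\mathcal X\to\pi_0\mathcal X\text{ is onto}\}-1,$$
$$t_{\mathbb F}(K)=\min\{j:\pi_0F_j\mathcal X\to H_0(\mathcal X;\mathbb F)\text{ is nonzero}\}+1$$
vanish on the unknot and satisfy the genus inequality in 1. For every stable operation $\theta$ of positive degree on $H^*(-;\mathbb F)$, the refinements of [LS2] satisfy $r_+^\theta\le r$ and $s_+^\theta\le t_{\mathbb F}$.

Thus $r$ and $t_{\mathbb F}$ bound the slice genus at least as well as $r_+^\theta$ and $s_+^\theta$ for all $\theta$ at once. For example, the computation in [LS2, §5] gives $t_{\mathbb F_2}=2$ for one chirality of $9_{42}$, although $s=0$.

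We do not decide whether the Morava K-theory homomorphisms differ from all the $s^{\mathbb F}$. Also, in [Sa, §4.2] Sano proposes to obtain the filtration by Whitney tricks in his flow category. We construct it by another method and make no claim about those moves.

### Method and conventions

The Bar-Natan TQFT evaluates a closed connected surface of genus $g$ with $d$ dots as
$$\varepsilon\big(x^d(2x-1)^g\big)=\begin{cases}1&d>0,\\ 1-(-1)^g&d=0.\end{cases}\tag{1}$$
These are the Euler characteristics of a point and of $S^{g-1}$. We realize these spaces inside the first cohomology of an embedded surface and prove a gluing formula for them. This gives a field theory valued in stable $\infty$-categories, to which we apply $\mathrm{THH}$.

The use of embedded cobordisms and K-theory for the Khovanov spectrum goes back to [HKK]. Our invariance proof adapts the usual cancellation arguments. The functoriality proof adapts the rigidity arguments of [Kh, BN, LLS3], and the duality argument follows [LLS1].

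A filtered spectrum $Y$ is a sequence $\cdots\to F^{j+1}Y\to F^jY\to\cdots$. Ours consist of finite spectra, vanish for $j\gg0$, and are constant for $j\ll0$, with value $|Y|$. The smash product is Day convolution. The filtered sphere $\mathbb S\{k\}$ has $F^j=\mathbb S$ for $j\le k$ and $F^j=0$ otherwise. We put $Y\{k\}=Y\wedge\mathbb S\{k\}$. We write $[n]$ for suspension, $(-)^\vee$ for duals, and $\mathbb S[M]=\Sigma^\infty_+M$.

## 2. Spaces attached to surfaces

In this section a cobordism $\Sigma:R\to R'$ is a compact surface in $\operatorname{int}D^2\times[0,1]$, a product near its boundary $R\times0\cup R'\times1$. It is *separated* if some diffeomorphism of $D^2\times[0,1]$, equal to the identity near $\partial D^2\times[0,1]$, moves its components so that their projections to $D^2$ are disjoint. Cycles on different components then have linking number zero.

### 2.1 The Seifert form

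Put $H(\Sigma)=H^1(\Sigma,\partial\Sigma;\mathbb R)$. Let $P$ be a component of genus $g$. Call $\xi\in H(P)$ *exact* if it maps to zero in $H^1(P)$. Then $\xi=\delta f$ for a function $f$ on the set of boundary circles. This *potential* is unique up to a constant.

Let $\hat H(P)$ be the quotient of $H(P)$ by the exact classes. Poincaré duality identifies $H(P)$ with $H_1(P)$ and $\hat H(P)$ with $H_1(\hat P)$. Here $\hat P\subset S^3$ is $P$ capped off by disjoint discs above and below $D^2\times[0,1]$.

If $z$ is Poincaré dual to $\xi$ and $z^+$ is its push-off from $P$, put
$$Q(\xi)=\kappa\operatorname{lk}(z,z^+).$$
The universal sign $\kappa=\pm1$ will be fixed in §4. The value of $Q$ does not depend on the orientation of $P$ or on the side used for the push-off.

**Lemma 2.1.** The form $Q$ descends to $\hat H(P)$ and has signature $(g,g)$. If $L\subset\hat H(P)$ is a $g$-dimensional subspace on which $Q\ge0$, then $L\setminus0\hookrightarrow\{Q\ge0\}\setminus0$ is a homotopy equivalence.

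*Proof.* The form is pulled back from the Seifert form of $\hat P$. By Mayer–Vietoris, $H_1(\hat P)=L_+\oplus L_-$, where $L_\pm$ are the Lagrangian subspaces of classes that bound on the two sides of $\hat P$. A cycle bounding in the complement of $\hat P$ links no cycle on $\hat P$. So for $z=z_++z_-$,
$$\operatorname{lk}(z,z^+)=\operatorname{lk}(z_+,z_-^+)-\operatorname{lk}(z_+,z_-^-)=\pm\, z_+\cdot z_-.$$
The intersection pairing between $L_+$ and $L_-$ is perfect, which gives the signature.

Split $\hat H(P)$ orthogonally into a positive and a negative definite subspace. Projection to the positive subspace is a deformation retraction of $\{Q\ge0\}\setminus0$ onto its nonzero vectors, and it is an isomorphism on $L$. ∎

### 2.2 The spaces

For a set $G$ of boundary circles of $P$, define
$$M^\circ(P,G)=\{\xi\text{ not exact}:Q(\xi)\ge0\}\ \cup\ \{\delta f:\min_Gf<\min_{\partial P\setminus G}f\}\ \subset H(P).$$
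We use $\min\varnothing=+\infty$, so the second set is empty when $G=\varnothing$.

A *cylinder* is an annulus with one incoming and one outgoing circle. If $P$ is a cylinder and $|G|=1$, then $M^\circ(P,G)$ is an open half-line, and we put $M(P,G)=M^\circ(P,G)\cup\{0\}$. We call this extra point *exceptional*; it will supply identity morphisms. In all other cases put $M=M^\circ$.

We use the following observation repeatedly.

$(*)$ *Let $N$ be a cone in a finite-dimensional vector space, containing $0$ and invariant under translation by a subspace $W$. If $O\subset W$ is nonempty and star-shaped, then $(N\setminus W)\cup O$ is contractible.*

To see this, choose a complement of $W$. First move the $W$-coordinate linearly to a star centre of $O$, and then shrink the other coordinate to zero.

For $G\neq\varnothing$, the set of potentials whose minima all lie in $G$ is star-shaped about the function equal to $-1$ on $G$ and $0$ elsewhere. So $(*)$ and Lemma 2.1 give
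$$M^\circ(P,G)\simeq M(P,G)\simeq\begin{cases}\text{point}&G\ne\varnothing,\\ S^{g-1}&G=\varnothing,\end{cases}\tag{2}$$
where $S^{-1}=\varnothing$.

Let $\Lambda(R)$ be the poset of labellings of the circles of $R$ by $\{x<1\}$. Given $\Sigma:R\to R'$ and labellings $a\in\Lambda(R)$, $b\in\Lambda(R')$, call a boundary circle *good* if it is incoming and labelled $x$, or outgoing and labelled $1$. Otherwise call it *bad*. Let $G_P$ be the set of good circles on the component $P$, and define
$$M_\Sigma(a,b)=\prod_PM(P,G_P)\subset H(\Sigma).$$
This subset grows when $a$ decreases or $b$ increases.

### 2.3 Composition

Let $\Sigma_1:R_0\to R_1$ and $\Sigma_2:R_1\to R_2$ be separated, with composite $\Sigma$. Call the components of $\Sigma_1$ and $\Sigma_2$ *pieces*, and the circles of $R_1$ *middle circles*. Extension by zero gives a sum map
$$H(\Sigma_1)\oplus H(\Sigma_2)\to H(\Sigma).$$
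Cycles in the interiors of distinct pieces have linking number zero. Hence on each component of $\Sigma$ the value of $Q$ is the sum of its values on the pieces.

Suppose a connected surface $B$ is obtained by gluing some pieces $P_i$ along some middle circles. Let $c(B)$ consist of the boundary circles of $B$ and the glued circles. Put $V_B=\bigoplus H(P_i)$, and let $W_B\subset V_B$ consist of the tuples whose sum is exact on $B$.

Represent each class by a closed form supported in the interior of its piece. A primitive of the sum is constant near each circle of $c(B)$. This identifies $W_B$ with the functions on $c(B)$ modulo constants. The restriction of such a function to $\partial P_i$ is a potential for the $i$-th class.

**Lemma 2.2.** The sum map takes $M_{\Sigma_1}(a,b)\times M_{\Sigma_2}(b,c)$ into $M_\Sigma(a,c)$.

*Proof.* Consider a component $B$ of $\Sigma$. We may assume it contains a middle circle. The inequality $Q\ge0$ is preserved, so suppose the sum is exact. Let $f$ be its potential on $c(B)$ and let $\mu=\min f$. If a bad circle of a piece has value $\mu$, the class on that piece must be exceptional.

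Each middle circle is bad for exactly one adjacent piece. If it has value $\mu$, that piece is therefore a cylinder whose other end lies in $\partial B$ and also has value $\mu$. So $\mu$ is attained on $\partial B$.

Suppose $\mu$ is attained at a bad circle of $\partial B$. The class on its piece is exceptional. The other end of that piece has value $\mu$ and is bad for the next piece, whose class is thus exceptional too. Then $B$ is a cylinder and the sum is exceptional. In every other case all the minima of $f$ on $\partial B$ are good, as required. ∎

**Proposition 2.3 (gluing).** The sum map induces a weak equivalence from the homotopy coend:
$$\int^{b\in\Lambda(R_1)}M_{\Sigma_1}(a,b)\times M_{\Sigma_2}(b,c)\ \xrightarrow{\ \simeq\ }\ M_\Sigma(a,c).$$

*Proof.* By (2) we may replace $M$ by $M^\circ$. The poset $\Lambda(R_1)$ is a product of arrows, so the coend is an iterated homotopy pushout, with one pushout for each middle circle $C$. If $C',C''$ are the two copies of $C$ in the pieces, that pushout has the form
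$$(\text{only }C'\text{ good})\longleftarrow(\text{neither good})\longrightarrow(\text{only }C''\text{ good}).$$
We glue one circle at a time.

For $B$ as above, let $N_B\subset V_B$ be the cone on which $Q\ge0$ on every piece. It is invariant under translation by $W_B$. For a set $G$ of boundary circles of $B$, put
$$U(B,G)=(N_B\setminus W_B)\cup\{f\in W_B:\min_Gf<\min_{c(B)\setminus G}f\}.$$
By $(*)$, this is contractible if $G\ne\varnothing$.

For a set $J$ of middle circles, glue the pieces along $J$ only, and let $U_J(G)$ be the product of the spaces $U(B,G\cap\partial B)$ over the resulting components. All these spaces are subsets of $H(\Sigma_1)\oplus H(\Sigma_2)$. The spaces $U_\varnothing(G)$ are the terms of the coend.

*Claim.* If $C\notin J$ and $C',C''\notin G$, the following is a homotopy pushout square of inclusions:
$$\begin{matrix}U_J(G)&\subset&U_J(G\cup C')\\ \cap&&\cap\\ U_J(G\cup C'')&\subset&U_{J\cup C}(G).\end{matrix}$$

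Let $B$ be the new component containing $C$. The other components contribute the same factor to all four corners, so we ignore them and assume $G\subset\partial B$. To check the inclusions, take an element of $U_J(G\cup C')$ that is exact on $B$. Its potential can attain its minimum only on $G\cup C$. It cannot do so at $C$, because $C''$ is bad. So the element lies in $U(B,G)$. The same argument applies to $C''$.

*Case 1: $C$ joins two different components $B'\supset C'$ and $B''\supset C''$.* Suppose $G$ meets $B'$. Then the top inclusion is an equivalence and both bottom spaces are contractible, so the square is a homotopy pushout. The case where $G$ meets $B''$ is symmetric.

Suppose $G=\varnothing$. Since $W_B=W_{B'}\times W_{B''}$, the space $U(B,\varnothing)$ is the union of the open subsets
$$N_{B'}\times(N_{B''}\setminus W_{B''})\quad\text{and}\quad(N_{B'}\setminus W_{B'})\times N_{B''}.$$
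Their intersection is $U_J(\varnothing)$. The inclusions of $U_J(C')$ and $U_J(C'')$ into these two sets are equivalences. This proves the claim in Case 1.

*Case 2: $C'$ and $C''$ lie on the same component $B'$.* If $G\neq\varnothing$, all four spaces are contractible. Suppose $G=\varnothing$. Here $N_B=N_{B'}$, and $W_B$ is the hyperplane $f(C')=f(C'')$ in $W_{B'}$. So $U(B,\varnothing)$ is the union of the open subset
$$(N_{B'}\setminus W_{B'})\cup\{f\in W_{B'}:f(C')<f(C'')\}$$
and the one with the opposite inequality. Their intersection is $U_J(\varnothing)$. They are contractible by $(*)$, and they contain the contractible spaces $U_J(C')$ and $U_J(C'')$ respectively. This proves the claim.

The squares are natural in $G$. By induction, the coend is the product of the spaces $U(B,G_B)$ over the components $B$ of $\Sigma$. It remains to show that the sum map $U(B,G_B)\to M^\circ(B,G_B)$ is an equivalence. If $G_B\ne\varnothing$, both sides are contractible.

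If $G_B=\varnothing$, divide both sides by the exact classes. We obtain the inclusion
$$(N_B/W_B)\setminus0\ \hookrightarrow\ \{Q\ge0\}\setminus0\subset\hat H(B).$$
Suppose $B$ has $m$ pieces $P_i$, of genera $g_i$, and $e$ middle circles. The surjection $V_B/W_B\to\bigoplus\hat H(P_i)$ has kernel of dimension $e-m+1$, by counting potentials. Choose a maximal positive definite subspace in each $\hat H(P_i)$, and let $L\subset V_B/W_B$ be the preimage of their sum. Then
$$\dim L=\sum g_i+e-m+1=g(B),$$
and $Q\ge0$ on $L$. Shrinking the negative parts deformation retracts $(N_B/W_B)\setminus0$ onto $L\setminus0$. Lemma 2.1 finishes the proof. ∎

## 3. A field theory with values in filtered spectra

### 3.1 The source

For $n\ge0$, consider the following $(2,1)$-category.

- An object is a pair $(R,k)$, where $k\in\mathbb Z$ and $R\subset D^2$ is a flat tangle with $2n$ fixed endpoints, possibly with closed components.
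- A morphism $(R,k)\to(R',k')$ is a cobordism $\Sigma\subset D^2\times[0,1]$, vertical near the side, with $k'=k+n-\chi(\Sigma)$.
- A 2-morphism is an isotopy class, relative to the boundary, of diffeomorphisms $\Sigma\to\Sigma'$ that extend to diffeomorphisms of $D^2\times[0,1]$ fixing its boundary.

Define separated cobordisms as in §2. Let $\mathcal B_n$ be the simplicial subset of the nerve consisting of the simplices all of whose edges are separated. It need not be an $\infty$-category. Inserting tangles into the holes of a planar arc diagram preserves separatedness, so it gives maps
$$\mathcal B_{n_1}\times\dots\times\mathcal B_{n_l}\to\mathcal B_n.\tag{3}$$

For $(R,k)\in\mathcal B_0$ and $a\in\Lambda(R)$, put $q(a)=k+\#\{1\text{'s}\}-\#\{x\text{'s}\}$. We usually omit $k$ from the notation. A good circle contributes $+1$ to $q(b)-q(a)$ and a bad circle contributes $-1$. So along an edge $\Sigma$,
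$$q(b)-q(a)=2\sum_P\big(g(P)+|G_P|-1\big).$$
Together with (2), this proves the next lemma.

**Lemma 3.1.** The space $M_\Sigma(a,b)$ is empty if $q(b)<q(a)$. If $q(b)=q(a)$, it is nonempty exactly when every component has $(g,|G_P|)=(0,1)$ or $(1,0)$. It is then equivalent to a finite set, with one factor $S^0$ for each component of genus one.

### 3.2 Stable categories

Let $\mathrm{Sp}^\omega$ denote finite spectra. Put $\mathcal A(R)=\operatorname{Fun}(\Lambda(R),\mathrm{Sp}^\omega)$. It is generated by the functors $h_a$ with $h_a(b)=\mathbb S$ for $b\ge a$ and $h_a(b)=0$ otherwise.

**Proposition 3.2.** The assignment $\mathcal A$ extends to a map from $\mathcal B_0$ to the $\infty$-category of stable $\infty$-categories. An edge $\Sigma$ acts by an exact functor $\Sigma_!$ with
$$\Sigma_!h_a=\mathbb S[M_\Sigma(a,-)].$$

*Proof.* An $m$-simplex $\sigma$ of $\mathcal B_0$ consists of objects $R_i$, cobordisms $\Sigma_{ij}$, and associative, unital identifications $\Sigma_{jk}\circ\Sigma_{ij}\cong\Sigma_{ik}$. Define a topological category $\mathcal M_\sigma$ over $[m]$ as follows. Its objects are the pairs $(i,a)$ with $a\in\Lambda(R_i)$, and its morphism spaces are the $M_{\Sigma_{ij}}(a,b)$. Composition is the sum map of Lemma 2.2, and identities are zero classes. Composition is strictly associative because isotopic diffeomorphisms act equally on cohomology.

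We identify $\mathcal M_\sigma$ with its coherent nerve. Its formation commutes with pullback along simplicial operators. By (2), the zero classes give an equivalence from $\Lambda(R_i)$ to its fibre over $i$.

An inner fibration is *flat*, or exponentiable, if over each 2-simplex the mapping spaces along the long edge are the coends of those along the other two edges. Pullback along a flat inner fibration takes inner anodyne maps to categorical equivalences; see [HA, §B.3] and [AF]. Proposition 2.3 says that $\mathcal M_\sigma\to\Delta^m$ is flat.

Let $\mathcal E$ be the simplicial set whose simplices are pairs consisting of a simplex $\sigma$ of $\mathcal B_0$ and a functor $\mathcal M_\sigma\to\mathrm{Sp}$. By flatness, $\mathcal E\to\mathcal B_0$ is an inner fibration. Its fibre over $R$ is equivalent to $\operatorname{Fun}(\Lambda(R),\mathrm{Sp})$. It is locally cocartesian, with transport given by left Kan extension:
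$$(\Sigma_!\Phi)(b)=\int^a\mathbb S[M_\Sigma(a,b)]\wedge\Phi(a).$$
Proposition 2.3 shows that locally cocartesian edges compose. So $\mathcal E\to\mathcal B_0$ is a cocartesian fibration [HTT, 2.4.2.8], and we may straighten it [HTT, §3.2]. The functors $\Sigma_!$ preserve $\mathcal A$, because the posets are finite and the spaces $M_\Sigma(a,b)$ have finite homotopy type. ∎

Let $F^j\mathcal A(R)$ consist of the functors that vanish on labellings with $q<j$. It is generated by the $h_a$ with $q(a)\ge j$. By Lemma 3.1, it is preserved by every $\Sigma_!$.

### 3.3 Taking traces

We use these standard properties of $\mathrm{THH}$ of small stable $\infty$-categories [BGT, HSS]:

- it is symmetric monoidal, with $\mathrm{THH}(\mathrm{Sp}^\omega)=\mathbb S$;
- it takes split exact sequences to cofibre sequences;
- it receives a natural trace map from algebraic K-theory, taking the class of $\mathbb S\in\mathrm{Sp}^\omega$ to $1$.

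Define a map $Z$ from $\mathcal B_0$ to filtered spectra by
$$F^jZ(R)=\mathrm{THH}(F^j\mathcal A(R)).$$

**Proposition 3.3.**

1. The objects $h_a$ give an equivalence $\bigvee_a\mathbb S\{q(a)\}\simeq Z(R)$.
2. In this basis, $H\mathbb Z\wedge Z$ is the filtered Bar-Natan TQFT.
3. There is an equivalence $Z(R)\wedge Z(R')\simeq Z(R\sqcup R')$. It is natural for diagrams in which $R$ and its cobordisms lie over a fixed subdisc, and $R'$ and its cobordisms lie over the complement.

*Proof.* (1) Let $\Lambda_j(R)$ be the set of labellings of degree $j$. No two of them are comparable. Restriction to $\Lambda_j(R)$ has a fully faithful left adjoint, given by left Kan extension. So there is a split exact sequence
$$F^{j+1}\mathcal A(R)\to F^j\mathcal A(R)\to\operatorname{Fun}(\Lambda_j(R),\mathrm{Sp}^\omega).\tag{4}$$
Hence the map in (1) is an equivalence on associated graded spectra. The filtrations are finite, so it is an equivalence.

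(2) Each $H\mathbb Z\wedge F^jZ(R)$ is concentrated in degree zero, and the filtration maps are injective on $\pi_0$. So it suffices to compute the maps on $\pi_0|Z(R)|=K_0\mathcal A(R)$. Identify this group with $A^{\otimes\pi_0R}$ by $[h_a]\mapsto a$.

The functionals $\Phi\mapsto\chi(\Phi(b))$ form a basis of the dual group. On one circle the functional is $\varepsilon$ if $b=x$, and $\varepsilon(x\cdot-)$ if $b=1$. We must therefore show that $\chi(M_\Sigma(a,b))$ is the Bar-Natan evaluation of $\Sigma$ capped off with one dot for each good circle. This follows by comparing the formulas (1) and (2).

(3) The spaces $M$ are products over components. So the external smash product of functors defines a pairing of the cocartesian fibrations in Proposition 3.2. It takes pairs of corepresentable functors to corepresentable functors, and hence preserves cocartesian edges. It also takes $F^i\times F^j$ into $F^{i+j}$. Applying $\mathrm{THH}$ gives a natural filtered map that matches the bases in part 1. ∎

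A saddle is an edge of $\mathcal B_2$. By (3), a tangle diagram $T$ with $N$ crossings and $2n$ endpoints therefore gives a cube
$$\{0<1\}^N\to\mathcal B_n,\qquad v\mapsto(T_v,\ |v|+n_+-2n_-).$$
For a link diagram $D$, define $Y(D)$ as a shifted total fibre:
$$Y(D)=\operatorname{tfib}_vZ(D_v)\,[n_-].$$
By Proposition 3.3, $H\mathbb Z\wedge F^jY(D)$ is the complex $F^jC(D)$, with $C^i$ in homotopical degree $-i$. Finally put
$$\mathcal X(D)=|Y(D)|^\vee,\qquad F_j\mathcal X(D)=\big(|Y(D)|/F^{j+1}Y(D)\big)^\vee.\tag{5}$$
Then $\mathcal X/F_{j-1}\mathcal X=(F^jY)^\vee$ and $F_j\mathcal X/F_{j-1}\mathcal X=(\operatorname{gr}^jY)^\vee$.

## 4. The associated graded

Let $\mathrm{Burn}$ be the $(2,1)$-category of finite sets and finite correspondences. Define $\rho:\mathrm{Burn}\to\mathrm{Sp}$ by letting $\rho(I)$ be the K-theory spectrum of finite sets over $I$ under disjoint union. By the Barratt–Priddy–Quillen theorem, $\rho(I)\simeq\bigvee_I\mathbb S$. We use three known facts.

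**(a)** The spectrum $\mathcal X^j_{Kh}(D)[n_-]$ is the total cofibre of $\rho\circ F^j_{Kh}$ [LLS1, Theorem 3 and §8]. Here $F^j_{Kh}$ is a functor from the opposite cube to $\mathrm{Burn}$. Its vertex sets are the generators of degree $j$, and its edge correspondences are the transposed $0/1$ matrices of the Khovanov edge maps.

Its bijections on square faces are forced, except on *ladybug* faces. In a ladybug face, a circle labelled $1$ splits and then merges to a circle labelled $x$ along both routes. Each route has two intermediate labellings. The *right ladybug matching* selects one of the two bijections between these pairs, by a rule invariant under orientation-preserving diffeomorphisms of $S^2$ [LS1, §5.4].

**(b)** A functor from a cube to $\mathrm{Burn}$ is determined up to natural isomorphism by its vertex sets, edge correspondences and face bijections [LLS2, Proposition 4.3].

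**(c)** $\mathrm{Burn}$ is the free semiadditive $\infty$-category on one object [Ha]. Hence $\rho$ takes transposition of correspondences to Spanier–Whitehead duality: both resulting functors on $\mathrm{Burn}^{op}$ preserve direct sums and take a point to $\mathbb S$.

**Proposition 4.1.** For one choice of the universal sign $\kappa$, we have $(\operatorname{gr}^jY(D))^\vee\simeq\mathcal X^j_{Kh}(D)$ for all $D$ and $j$.

*Proof.* Restrict the categories $\mathcal M_\sigma$ over the cube to the objects of degree $j$. By Lemma 3.1, their mapping spaces are equivalent to finite sets. If $q(a)=q(c)=j$, the same lemma shows that only labellings of degree $j$ contribute to the coend in Proposition 2.3. Thus for $u\le v\le w$, composition gives a bijection
$$\coprod_{b\in\Lambda_j(D_v)}\pi_0M_{\Sigma_{uv}}(a,b)\times\pi_0M_{\Sigma_{vw}}(b,c)\cong\pi_0M_{\Sigma_{uw}}(a,c).$$
These data form a functor $\Gamma^j$ from the cube to $\mathrm{Burn}$.

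In particular the restricted categories are again flat. The construction of Proposition 3.2, applied to them, makes $v\mapsto\operatorname{Fun}(\Lambda_j(D_v),\mathrm{Sp}^\omega)$ a cube of stable categories. Restriction to degree $j$ takes the functor corepresented by $a$ to the corresponding corepresentable functor if $q(a)=j$, and to zero if $q(a)>j$. So it preserves cocartesian edges on $F^j\mathcal A$, and (4) is a sequence of cubes. Therefore
$$\operatorname{gr}^jZ(D_v)\simeq\mathrm{THH}\big(\operatorname{Fun}(\Lambda_j(D_v),\mathrm{Sp}^\omega)\big)$$
as cubes.

The same construction with finite sets in place of spectra gives the cube of categories of finite sets over $\Lambda_j(D_v)$, with transport by the correspondences of $\Gamma^j$. The functor $\mathbb S[-]$ maps this cube to the preceding one and preserves coproducts. Passing to K-theory and applying the trace gives a map of cubes
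$$\rho\,\Gamma^j(v)\to\operatorname{gr}^jZ(D_v).$$
At each vertex it matches the bases of two wedges of $0$-spheres, so it is an equivalence.

By (a)–(c), it remains to compare the edges and faces of $\Gamma^j$ with those of the transpose of $F^j_{Kh}$.

*Edges.* All components have genus zero. By Lemma 3.1, the correspondence has one element when each component has exactly one good circle, and is empty otherwise. This gives the identity on cylinders and the rules
$$1\otimes1\mapsto1,\quad 1\otimes x\mapsto x,\quad x\otimes1\mapsto x;\qquad x\mapsto x\otimes x,\quad1\mapsto1\otimes x+x\otimes1.$$
These are Khovanov's edge maps.

*Ladybug faces.* The relevant component $P$ is a twice-punctured torus with no good circles. Along the first route, let $C_1,C_2$ be the middle circles. Both pieces are planar, so their classes have potentials $f_1,f_2$. Up to a fixed sign, the sum in $\hat H(P)=H_1(\hat P)$ is
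$$\big(f_1(C_1)-f_1(C_2)+f_2(C_2)-f_2(C_1)\big)[C_1].$$
If $(C_1,C_2)$ is labelled $(x,1)$, then $f_1$ has its strict minimum at $C_2$ and $f_2$ has its strict minimum at $C_1$. The coefficient is then positive. For the labelling $(1,x)$ it is negative. So the two composites lie on the two rays of $\mathbb R[C_1]$.

The other route similarly gives the two rays of a line $\mathbb R[C_1']$. The surface $P$ retracts to a graph with two vertices and four edges $e_1,\dots,e_4$, the consecutive arcs of the initial circle. Both boundary circles represent $\pm\sum e_i$, and we may take $[C_1]=e_1+e_2$ and $[C_1']=e_2+e_3$. So the two lines are distinct in $\hat H(P)$. They are the two null lines of $Q$, since a level circle has self-linking zero.

The set $\{Q\ge0\}\setminus0$ thus consists of two opposite closed quadrants with the origin removed. Each contains one ray of each line, and this is the face bijection of $\Gamma^j$. Changing $\kappa$ selects the other two quadrants, and hence the other bijection.

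This rule depends only on $P\subset S^2\times[0,1]$, and is invariant under orientation-preserving diffeomorphisms of $S^2$. Any two ladybug configurations are related by such a diffeomorphism. So one value of $\kappa$ gives the right ladybug matching on every ladybug face of every diagram. ∎

We fix this value of $\kappa$.

## 5. Proof of Theorem A

Filter the total fibre defining $Y(D)$ by $|v|$. By Proposition 3.3, the successive quotients are wedges of the filtered spheres $\mathbb S\{q(a)\}[n_--|v|]$, and the connecting maps give the differential of $C(D)$.

Dually, $\mathcal X(D)$ is built from one cell of dimension $|v|-n_-$ for each generator $a$. This cell is attached to filtration level $q(a)$ of the preceding skeleton. Choosing cellular representatives of the attaching maps gives the CW structure and part 1.

Part 2 is Proposition 4.1. That equivalence comes from an equivalence of cubes matching the generators, so it respects the identifications with Khovanov homology.

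For part 3, choose a point on each component of $D$. Insert a small circle labelled $x$ near the $i$-th point, using Proposition 3.3(3), and merge it into $D$ by a saddle. This gives a self-map $x_i$ of $|Y(D)|$ that induces multiplication by $x$ at that point.

The homology of $C(D)$ is free on the canonical classes $\alpha_o$, indexed by the orientations $o$ [Sa, §2.1]. In $\alpha_o$, the circle through the $i$-th point is labelled $x$ or $x-1$, according to the direction of $o$ on the $i$-th component. So $x_i$ fixes or kills $\alpha_o$ accordingly. A suitable composite $p_o$ of maps $x_i$ and $1-x_i$ therefore induces the projection onto $\mathbb Z\alpha_o$.

The mapping telescope of $p_o$ is bounded below and has homology $\mathbb Z$ in one degree, so it is a sphere. The map from $|Y(D)|$ to the sum of these telescopes is a homology isomorphism, and hence an equivalence. Dualizing proves part 3.

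For Lee's complex, regard the $F^jY(D)$, for $j$ of the parity that occurs, as a graded module over the free $\mathbb E_1$-algebra $\mathbb S[h]$. The generator $h$ acts by $F^{j+2}\to F^j$. Extend scalars along $h\mapsto2h$. This commutes with the augmentation $h\mapsto0$, so the associated graded does not change. Filtered spheres are free modules, so the cells do not change either. The new cellular complex is that of $\mathbb Z[x]/(x^2-2x)$ with the same counit. In the filtered basis $1,\ y=x-1$, this is Lee's algebra $\mathbb Z[y]/(y^2-1)$. Now dualize as in (5). ∎

## 6. Proof of Theorem B

We prove the corresponding statements for $Y$, and then dualize.

### 6.1 Local maps

Let $\mathcal P_n$ be the free stable $\infty$-category on $\mathcal B_n$. Concretely, it is the stable subcategory of $\operatorname{Fun}(\mathcal B_n^{op},\mathrm{Sp})$ generated by the representable functors. The maps (3) extend to functors that are exact in each variable, and $Z$ extends to an exact functor on $\mathcal P_0$. For a tangle diagram $T$, put
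$$\langle T\rangle=\operatorname{tfib}_v(T_v,\ |v|+n_+-2n_-)\,[n_-]\in\mathcal P_n.$$
This is compatible with planar gluing, and $Y(D)=Z\langle D\rangle$.

Let $\mathrm{BN}_n$ be Bar-Natan's additive category of graded flat tangles and degree-preserving dotted cobordisms, for the algebra $\mathbb Z[h,x]/(x^2-hx)$. In it, $R\sqcup\bigcirc\cong R\{1\}\oplus R\{-1\}$. The cup is the inclusion of the first summand and the cap is the projection onto the second.

The evident map $\mathcal B_n\to\mathrm{BN}_n$ extends to an exact functor $\ell$ from $\mathcal P_n$ to bounded complexes over $\mathrm{BN}_n$. It respects gluing and takes $\langle T\rangle$ to Bar-Natan's tangle complex. By Proposition 3.3(2), $H\mathbb Z\wedge Z$ factors through $\ell$.

Call a morphism of $\mathcal P_n$ a *weak equivalence* if $\ell$ takes it to a homotopy equivalence. Gluing preserves weak equivalences. By the homology Whitehead theorem, $Z$ takes them to equivalences.

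A *local map* is a zigzag in $\mathcal P_n$ whose backward arrows are weak equivalences. A local map $\langle T\rangle\{k\}\to\langle T'\rangle$ induces a homotopy class of filtered maps $Y(D)\{k\}\to Y(D')$ whenever $D'$ is obtained from $D$ by replacing $T$ with $T'$. These classes have three properties.

- **(L1)** Local maps in disjoint discs commute, because (3) is defined on a product.
- **(L2)** They commute with planar isotopies that carry their discs along, because the trace of an isotopy is a natural equivalence on $\mathcal B_0$.
- **(L3)** A local map on one part of a split diagram induces its smash product with the identity, by Proposition 3.3(3).

Births, deaths, saddles and planar isotopies give local maps directly.

### 6.2 Reidemeister moves

We suppress the shifts, which agree just as they do for the Khovanov complex.

**Move I.** Let $I$ be an arc. The two kinks give the fibre of the merge $m:I\sqcup\bigcirc\to I$ and the cofibre of the split $\Delta:I\to I\sqcup\bigcirc$. In $\mathrm{BN}_1$, the pairs $(m,\mathrm{cap})$ and $(\Delta,\mathrm{cup})$ each identify $I\sqcup\bigcirc$ with a sum of two shifted arcs. So the composites
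$$\operatorname{fib}(m)\to I\sqcup\bigcirc\xrightarrow{\rm cap}I,\qquad I\xrightarrow{\rm cup}I\sqcup\bigcirc\to\operatorname{cofib}(\Delta)$$
are weak equivalences.

**Move II.** Write the square of resolutions so that $T_{10}$ is the uncrossed tangle and $T_{01}=R\sqcup\bigcirc$. Then $T_{00}$ and $T_{11}$ are isotopic to $R$. Let $\Omega$ be the cofibre of the cup $R\to T_{01}$.

The square maps to the square with vertices $(T_{00},T_{10},\Omega,0)$. The fibre of this map is supported on the edge $R\to T_{11}$, which is a weak equivalence. The square with only the vertex $T_{10}$ also maps to $(T_{00},T_{10},\Omega,0)$. The cofibre of that map is supported on the edge $T_{00}\to\Omega$, which is again a weak equivalence. Taking total fibres gives a zigzag of weak equivalences between the two sides of the move.

**Move III.** Given move II, it suffices to compare $\sigma_1\sigma_2\sigma_1$ with $\sigma_2\sigma_1\sigma_2$, with arbitrary orientations. Here $\sigma_i$ has the identity as its $0$-resolution and the cup-cap tangle $e_i$ as its $1$-resolution.

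In the cube for $\sigma_1\sigma_2\sigma_1$, the vertex $101$ is $e_1\sqcup\bigcirc$ and the vertex $111$ is $e_1$, up to isotopy. Let $\Pi=\{0,1\}^3\setminus\{111\}$. Capping the circle at the maximal element $101$ gives a diagram $\Phi:\Pi\to\mathcal B_3$. Extend $\Phi$ by zero at $111$.

The original cube maps to this extension. The fibre is supported on the edge $\operatorname{fib}(\mathrm{cap})\to T_{111}$, which is a weak equivalence. Hence $\langle\sigma_1\sigma_2\sigma_1\rangle$ is weakly equivalent to a shift of $\operatorname{colim}_\Pi\Phi$.

Let $\Pi'$ be the poset
$$1<\{e_1,e_2\}<\{e_1e_2,\ e_2e_1\}.$$
Recording the isotopy class of $\Phi(v)$ gives an order-preserving map $\pi:\Pi\to\Pi'$. Every cobordism in $\Phi$ is a union of discs. Two unions of discs with the same boundary are related by a unique 2-morphism. So $\Phi\simeq\Phi'\circ\pi$, where $\Phi':\Pi'\to\mathcal B_3$ is the diagram of these five tangles and the disc cobordisms between them.

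The map $\pi$ is cofinal by [HTT, 4.1.3.1]. Indeed, $\{v:\pi(v)\ge w\}$ has a least element unless $w=e_1$. For $w=e_1$ it is the contractible zigzag
$$110>100<101>001<011.$$
Thus $\operatorname{colim}\Phi\simeq\operatorname{colim}\Phi'$. The same argument for $\sigma_2\sigma_1\sigma_2$ gives the same diagram $\Phi'$ and the same shift.

This proves invariance. For a Reidemeister tangle, the degree-zero endomorphisms of its complex up to homotopy form the ring $\mathbb Z$: they are the top quantum degree of the homology of an unlink (see [Kh] and [BN, §8]). So $\ell$ takes our Reidemeister equivalences to Bar-Natan's, up to sign.

### 6.3 Functoriality

A movie of a cobordism $S$ now gives a map $Y(D)\{\chi(S)\}\to Y(D')$ that lifts Bar-Natan's chain map up to sign. For a tangle diagram $T$, write $\bar T$ for its reflection with reversed orientation.

**Lemma 6.1.** Let $\varphi,\psi:\langle T\rangle\{k\}\to\langle T'\rangle$ be local maps with $\ell\varphi\simeq\pm\ell\psi$. Suppose $T'\cup\bar T$ represents an unlink. Then for every link diagram $D$ containing $T$, the induced maps $Y(D)\{k\}\to Y(D')$ are homotopic up to the same sign.

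*Proof.* Rotating $T$ through a half-circle in one extra dimension gives a cobordism from the empty link to $T\cup\bar T$. Choose a movie for it, and let $u:\mathbb S\{i\}\to Y(T\cup\bar T)$ be the resulting map.

Define a self-map $\Psi$ of $Y(D)$ by the following movie.

1. Create $T\cup\bar T$ in a small disc next to the old copy of $T$.
2. Perform nested saddles, one for each endpoint of $T$. They join the rest of $D$ to the new copy of $T$, and the old copy to $\bar T$.
3. Remove the union of the old copy and $\bar T$ by the reverse of the creation movie.
4. Move the new copy into place by a planar isotopy.

This cobordism is the product cobordism with an S-shaped bend in $T\times[0,1]$. It is isotopic to the product. By functoriality of the filtered Bar-Natan complex [BN; LS2, §2], $\Psi$ is a homology equivalence on every filtration level. So $\Psi$ is an equivalence.

Steps 2 and 3 take place away from the new copy of $T$. By (L1)–(L3), there is therefore a single map $\Theta$ with
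$$\varphi\circ\Psi\simeq\Theta\circ(\mathrm{id}\wedge\varphi u),\qquad\psi\circ\Psi\simeq\Theta\circ(\mathrm{id}\wedge\psi u).$$
Here $\varphi u$ and $\psi u$ lie in $\pi_0F^{i+k}Y(T'\cup\bar T)$. By invariance, $Y(T'\cup\bar T)$ is a wedge of filtered $0$-spheres, so these classes are determined by their images in homology. Thus $\varphi u=\pm\psi u$. Cancelling $\Psi$ proves the lemma. ∎

Two movies of isotopic cobordisms differ by planar isotopies, exchanges of distant moves, and the fifteen movie moves of [CS]. The first two are handled by (L2) and (L1).

In each movie move, the initial and final tangles $T,T'$ have $T'\cup\bar T$ an unlink. In the numbering of [BN, §8], this link is the double of a trivial tangle for moves 1–11, and an unknot or a two-component unlink for moves 12–15. The two chain maps in each move agree up to sign and homotopy [BN, §8], so Lemma 6.1 applies. The lemma also shows that, up to sign, a Reidemeister map does not depend on how the move is identified with its standard model.

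Composition corresponds to concatenation of movies. Dualizing proves part 1.

### 6.4 Products and duals

Part 2 follows from Proposition 3.3(3) by taking total fibres.

For part 3, note that reversing all orientations does not change $Y$. The two bent copies of $L\times[0,1]$ have Euler characteristic zero, so they give filtered maps
$$\mathbb S\{0\}\to Y(L)\wedge Y(mL),\qquad Y(mL)\wedge Y(L)\to\mathbb S\{0\}.$$
By part 1 and (L3), both zigzag composites are $\pm\mathrm{id}$. So $Y(mL)$ is the dual of $Y(L)$ in filtered spectra. Explicitly,
$$F^{-j}Y(mL)\simeq\big(|Y(L)|/F^{j+1}Y(L)\big)^\vee=F_j\mathcal X(L).$$
The dual of the left side is $\mathcal X(mL)/F_{-j-1}\mathcal X(mL)$. ∎

## 7. Proof of Theorem C

### 7.1 The reduced spectrum

The closure of a flat tangle in $\mathcal B_1$ has a marked circle. Let $\tilde{\mathcal A}\subset\mathcal A$ be generated by the $h_a$ whose marked label is $x$. Equivalently, it consists of the functors that invert every arrow changing only the marked label.

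Along an edge of $\mathcal B_1$, the two marked circles lie on one component. If the incoming marked label is $x$, the space attached to this component is contractible for either outgoing label. So $\Sigma_!$ preserves $\tilde{\mathcal A}$. Put
$$F^j\tilde Z=\mathrm{THH}(\tilde{\mathcal A}\cap F^{j-1}\mathcal A).$$
For a knot $K$ presented by a long knot diagram $T$, put $\tilde Y(K)=\tilde Z\langle T\rangle$. As in Proposition 3.3, its cellular complex is the reduced complex $xC(K)\{1\}$, and $H\mathbb Z\wedge\tilde Z$ factors through $\ell$. So §6.2 shows that $\tilde Y(K)$ is a knot invariant. The reduced complex has homology $\mathbb Z$ in degree zero, so $|\tilde Y(K)|\simeq\mathbb S$.

Take the external product and then merge the two marked circles. This sends $(h_a,h_{a'})$ to the corepresentable functor of the combined labelling, with marked label $x$. It is natural on $\mathcal B_1\times\mathcal B_1$ and is a bijection on reduced generators that preserves their degrees. Hence
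$$\tilde Y(K\#K')\simeq\tilde Y(K)\wedge\tilde Y(K').\tag{6}$$

A connected cobordism between knots induces an isomorphism on $H^*(C)$ over every field [LS2, Proposition 2.4], and hence over $\mathbb Z$. Straightening an arc between its ends presents a genus $g$ cobordism as a cobordism of long knots. A movie of it gives
$$\tilde Y(K)\{-2g\}\to\tilde Y(K').\tag{7}$$
On underlying homology, this is the summand of that isomorphism cut out by the idempotent $x$. So (7) has degree $\pm1$ on the underlying spheres.

### 7.2 Parts 1 and 2

Define
$$s_E(K)=\max\{j:\ 1\in\pi_0E\text{ lies in the image of }E_0(F^j\tilde Y(K))\to E_0(|\tilde Y(K)|)=\pi_0E\}.$$
This is an even integer, because the reduced quantum degrees are even. It vanishes on the unknot. The map (7) and the map for the reversed cobordism give the genus inequality.

Suppose $K$ has a positive diagram with $N$ crossings and $c$ Seifert circles. Every reduced generator has degree at least $N-c+1$, which is twice the genus of Seifert's surface. So
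$$2g_4(K)\le N-c+1\le s_E(K)\le2g_4(K).$$

Now let $E$ be as in part 2, so that every $E$-module is free. Put $s=s_E(K)$ and $V=E\wedge\tilde Y(K)$, and identify $|V|$ with $E$. By the definition of $s$, there is a map of filtered modules $E\{s\}\to V$ that is the identity on underlying modules.

The image of $\pi_*F^{s+1}V$ in $\pi_*E$ is a graded submodule not containing $1$, so it is zero. Thus $E\to|V|/F^{s+1}V$ is injective on homotopy and has a retraction. This retraction gives a filtered map $V\to E\{s\}$ that is also the identity on underlying modules.

Smash both maps with $\tilde Y(K')$ and apply (6). We obtain filtered maps in both directions between $E\wedge\tilde Y(K\#K')$ and $E\wedge\tilde Y(K')\{s\}$, each preserving the class $1$. Hence
$$s_E(K\#K')=s_E(K)+s_E(K').$$

Finally, the generator of the reduced homology is a canonical class, and the canonical classes have filtration degree $s^{\mathbb F}-1$ in $H^*(C\otimes\mathbb F)$ [Sa, §8.3]. The inclusion $xC\subset C$ therefore gives $s_{H\mathbb F}\le s^{\mathbb F}$. Both sides are concordance homomorphisms, so they are equal.

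### 7.3 Part 3

By Theorem B, a connected genus $g$ cobordism gives a map $\mathcal X(K')\to\mathcal X(K)$ taking $F_j$ to $F_{j+2g}$. It is an equivalence of underlying spectra, since it is a homology isomorphism. Applying this in both directions gives the genus inequalities for $r$ and $t_{\mathbb F}$. The unknot has two $0$-cells, in filtration levels $-1$ and $1$, so both invariants vanish on it.

We recall the definitions of [LS2]. For odd $q$, let $I_q\subset H^0(\mathcal X;\mathbb F)=\mathbb F^2$ be the image of those classes in $H^0(\mathcal X/F_{q-1}\mathcal X;\mathbb F)$ whose restriction to $\mathcal X^q_{Kh}$ lies in the image of $\theta$. In these terms, using Theorem A,
$$r_+^\theta=\max\{q:I_q\ne0\}+1,\qquad s_+^\theta=\max\{q:I_q=\mathbb F^2\}+3.$$

Let $\gamma:\mathbb S\to F_q\mathcal X$ be any map. The pullback of an element of $I_q$ along $\gamma$ can be computed through $F_q\mathcal X/F_{q-1}\mathcal X=\mathcal X^q_{Kh}$. So it is $\theta$ applied to a cohomology class of $\mathbb S$ in negative degree, and it vanishes. Thus $I_q$ annihilates the image of $\pi_0F_q\mathcal X$ in $H_0(\mathcal X;\mathbb F)$.

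If $I_q\neq0$, then $\pi_0F_q\mathcal X\to\pi_0\mathcal X$ is not onto. The filtration changes only at odd integers, so $r\ge q+1$. If $I_q=\mathbb F^2$, then the image of $\pi_0F_q\mathcal X$ in $H_0(\mathcal X;\mathbb F)$ is zero, so $t_{\mathbb F}\ge q+3$. Therefore $r_+^\theta\le r$ and $s_+^\theta\le t_{\mathbb F}$. ∎

## References

- **[AF]** D. Ayala, J. Francis, *Fibrations of ∞-categories*, Higher Structures 4 (2020).
- **[BN]** D. Bar-Natan, *Khovanov's homology for tangles and cobordisms*, Geom. Topol. 9 (2005).
- **[BGT]** A. Blumberg, D. Gepner, G. Tabuada, *A universal characterization of higher algebraic K-theory*, Geom. Topol. 17 (2013).
- **[CS]** J. S. Carter, M. Saito, *Reidemeister moves for surface isotopies and their interpretation as moves to movies*, J. Knot Theory Ramifications 2 (1993).
- **[Ha]** Y. Harpaz, *Ambidexterity and the universality of finite spans*, Proc. London Math. Soc. 121 (2020).
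- **[HSS]** M. Hoyois, S. Scherotzke, N. Sibilla, *Higher traces, noncommutative motives, and the categorified Chern character*, Adv. Math. 309 (2017).
- **[HKK]** P. Hu, D. Kriz, I. Kriz, *Field theories, stable homotopy theory and Khovanov homology*, arXiv:1203.4773.
- **[Kh]** M. Khovanov, *An invariant of tangle cobordisms*, Trans. Amer. Math. Soc. 358 (2006).
- **[LLS1]** T. Lawson, R. Lipshitz, S. Sarkar, *Khovanov homotopy type, Burnside category and products*, Geom. Topol. 24 (2020).
- **[LLS2]** T. Lawson, R. Lipshitz, S. Sarkar, *The cube and the Burnside category*, arXiv:1505.00512.
- **[LLS3]** T. Lawson, R. Lipshitz, S. Sarkar, *Homotopy functoriality for Khovanov spectra*, arXiv:2104.12907.
- **[Li]** R. Lipshitz, *On Khovanov local equivalence groups*, arXiv:2610.37595.
- **[LS1]** R. Lipshitz, S. Sarkar, *A Khovanov stable homotopy type*, J. Amer. Math. Soc. 27 (2014).
- **[LS2]** R. Lipshitz, S. Sarkar, *A refinement of Rasmussen's s-invariant*, Duke Math. J. 163 (2014).
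- **[LS3]** R. Lipshitz, S. Sarkar, *Spatial refinements and Khovanov homology*, Proc. ICM 2018, vol. II.
- **[HTT]** J. Lurie, *Higher Topos Theory*, Princeton University Press, 2009.
- **[HA]** J. Lurie, *Higher Algebra*, 2017.
- **[Ra]** J. Rasmussen, *Khovanov homology and the slice genus*, Invent. Math. 182 (2010).
- **[Sa]** T. Sano, *A Bar-Natan homotopy type*, arXiv:2102.07529.
- **[Sc]** D. Schütz, *On an integral version of the Rasmussen invariant*, arXiv:2202.00445.
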